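\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,amsfonts,url}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\gm}{\gamma_{\rm min}}
\newcommand{\Sp}{{\rm Sp}}

\title{Curve classes on abelian varieties over number fields and the Abel-Jacobi map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimal curve class of a principally polarized abelian variety defined over a number field. Under mild conditions on the Galois action, we prove that the Ceresa cycle of every $1$-cycle of odd class has infinite order modulo algebraic equivalence. These conditions hold for the intermediate Jacobians of $100\%$ of the cubic threefolds over $\Q$. Such a cubic can thus be stably rational over $\mathbb{C}$ only if the Griffiths group of $1$-cycles of its intermediate Jacobian is not torsion. We also show that the integral Hodge conjecture on a suitable isogeny class forces the Griffiths group to have infinite rank. In dimension $3$, this gives unconditionally a version over number fields of Nori's infinite generation theorem.
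\end{abstract}

\section{Introduction}
This paper is concerned with the integral Hodge conjecture for curve classes on abelian varieties defined over $\overline{\Q}$. Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$, and let $\gm=\theta^{g-1}/(g-1)!$ be its minimal class. The interest of this class comes from the following results of Beckmann and de Gaay Fortman \cite{BdGF} and Voisin \cite{Vjems}, \cite{Vcycle}.

\begin{theo}\label{theovoisin} Over $\mathbb{C}$, the following hold.

(i) The class $\gm$ is algebraic if and only if $A$ satisfies the integral Hodge conjecture for curve classes, if and only if $A$ is a direct summand in a product of Jacobians.

(ii) A smooth cubic threefold has a decomposition of the diagonal if and only if the minimal class of its intermediate Jacobian is algebraic. In particular, this class is algebraic when the cubic is stably rational.
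\end{theo}

For very general varieties, the problem has since been solved by Engel, de Gaay Fortman and Schreieder.

\begin{theo}\label{theoEGFS} {\rm \cite{EGFS}} Let $A$ be a very general principally polarized abelian variety of dimension $g\geq4$, or the intermediate Jacobian of a very general cubic threefold. Then the class of any curve in $A$ is an even multiple of $\gm$.
\end{theo}

Further divisibilities are obtained in \cite{ES}, and applications to stable birational types in \cite{Vstable}. The words ``very general'' cannot be omitted, as Tschinkel and Zhang \cite{TZ} constructed smooth stably rational cubic threefolds. Since countably many subvarieties of the moduli space have to be removed, Theorem \ref{theoEGFS} says nothing about the following question, which to our knowledge is open.

\begin{question}\label{question} Is there a principally polarized abelian variety over $\overline{\Q}$ whose minimal class is not algebraic? Is there a smooth cubic threefold over $\overline{\Q}$ which is not stably rational?
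\end{question}

Over $\overline{\F}_p$, the Tate conjecture for surfaces implies that the $\ell$-adic minimal class is algebraic for $\ell\neq p$, by a theorem of Schoen \cite{Schoen}. We do not answer Question \ref{question}. What we prove is that, over a number field, the parity of a curve class is controlled by its Abel-Jacobi invariant.

Let $K$ be a number field with absolute Galois group $G_K$, and assume that $(A,\theta)$ is defined over $K$. Let $T$ be the $2$-adic Tate module of $A$, with its Weil pairing $\langle\,,\,\rangle$, and let $V=T\otimes\Q_2$. If $Z$ is a $1$-cycle on $A$ defined over a finite extension $L$ of $K$, we put $Z^-=(-1)_*Z$. The Ceresa cycle $Z-Z^-$ is homologous to $0$, so it has a $2$-adic Abel-Jacobi invariant in $H^1(L,\bigwedge^3V(-1))$. We denote by
$$\nu(Z)\in H^1(L,P),\qquad P:=\textstyle\bigwedge^3V(-1)/(\gm\wedge V),$$
its primitive part. We write ${\rm Griff}_1(A)$ for the group of homologically trivial $1$-cycles on $A_{\Kb}$ modulo algebraic equivalence.

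\begin{Defi}\label{defigen} We say that $A$ is arithmetically general if $g\geq 3$ and the following two conditions hold.

(1) At some place $v\nmid 2$ of $K$, $A$ has semistable reduction of toric rank $r\geq1$. If $r=1$, the abelian part of the reduction is not supersingular.

(2) Either (a) the image of $G_K$ contains $\Sp(T)$, or (b) $g\geq4$, $r=1$, and this image contains the stabilizer in $\Sp(T)$ of a quadratic form $q$ on $T/2T$ which refines $\langle\,,\,\rangle$ and is nonzero on the toric part at $v$.
\end{Defi}

Our main result is the following

\begin{theo}\label{theomain} Let $A$ be arithmetically general, and let $Z$ be a $1$-cycle on $A_{\Kb}$ whose class is an odd multiple of $\gm$. Then $\nu(Z)\neq0$, and $Z-Z^-$ has infinite order in ${\rm Griff}_1(A)$.
\end{theo}

The first consequence is that the Chow-theoretic version of the minimal class is not integral, over any extension of $K$.

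\begin{coro}\label{corofourier} Let $A$ be arithmetically general and let $\Theta$ be a symmetric theta divisor. Then $\Theta^{g-1}/(g-1)!\in{\rm CH}_1(A_{\Kb})_\Q$ does not come from ${\rm CH}_1(A_{\Kb})$, even modulo algebraic equivalence. In particular, $A_{\Kb}$ has no integral Fourier transform: the Chern character of the Poincar\'e bundle does not lift to an integral cycle.
\end{coro}

\begin{rema}{\rm Applied to a curve in its Jacobian, Theorem \ref{theomain} gives the conclusion of Ceresa's theorem \cite{Ceresa} for every curve over a number field with arithmetically general Jacobian. The first examples of this kind over number fields are due to Harris and Bloch, see \cite{Bloch}. We refer to \cite{GZ} for an approach by heights.}
\end{rema}

Case (b) of Definition \ref{defigen} is designed for cubic threefolds. We order the cubic forms in five variables with integral coefficients by the size of their coefficients.

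\begin{theo}\label{theocubic} For $100\%$ of the cubic threefolds $X$ over $\Q$, the intermediate Jacobian $J$ of $X$ is arithmetically general. For such an $X$, at least one of the following holds.

(i) $X_{\mathbb{C}}$ has no decomposition of the diagonal, hence is not stably rational.

(ii) ${\rm Griff}_1(J)\otimes\Q\neq0$.
\end{theo}

\begin{rema}\label{remaselmer}{\rm The classes $\nu(Z)$ belong to the Bloch-Kato Selmer group of $P$ (see \cite{NN}). According to the Bloch-Kato conjecture, stable rationality of $X_{\mathbb{C}}$ would therefore force the $L$-function of $P$ over some number field to vanish at its central point. As $P$ is self-dual, such a vanishing can be caused by the sign of the functional equation, so Theorem \ref{theocubic} should not be read as evidence for (i).}
\end{rema}

Our last result concerns isogeny classes. We consider the following two situations.

\smallskip
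(S) The image of $G_K$ contains an open subgroup of ${\bf G}:=\Sp(V)$.

(U) An imaginary quadratic field in which $2$ splits acts on $A$ up to isogeny, the Rosati involution inducing complex conjugation. This gives a decomposition $V=V_1\oplus V_2$ into Lagrangian subrepresentations. The image of $G_K$ contains an open subgroup of ${\bf G}:={\rm SL}(V_1)\subset \Sp(V)$.
\smallskip

\begin{theo}\label{theoisog} Let $A$ be of dimension $g\geq3$ and of type (S) or (U). Assume that $A$ has semistable reduction of toric rank at least $2$ at a place $v\nmid2$. Then at least one of the following holds.

(i) There is a principally polarized abelian variety over $\Kb$, isogenous to $A$, on which the class of every curve is an even multiple of the minimal class.

(ii) The vector space ${\rm Griff}_1(A)\otimes\Q$ is infinite dimensional.
\end{theo}

In case (U), the cycles in (ii) are detected in a quotient of $P$ which is not self-dual, in contrast with Remark \ref{remaselmer}. To answer the first part of Question \ref{question} positively, it would suffice to find one such $A$ for which the Selmer rank of this quotient is bounded over all number fields.

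In dimension $3$, every principally polarized abelian variety over $\Kb$ is a product of Jacobians, which excludes (i). Furthermore, (S) holds as soon as ${\rm End}(A_{\Kb})=\Z$, by Serre \cite{SerreOpen}. We thus get the following result, which Nori \cite{Nori} proved for the very general abelian threefold.

\begin{coro}\label{coronori} Let $A$ be a principally polarized abelian threefold over a number field, with ${\rm End}(A_{\Kb})=\Z$, having semistable reduction of toric rank at least $2$ at a place $v\nmid2$. Then ${\rm Griff}_1(A)$ has infinite rank.
\end{coro}

Let us say where the ingredients of the proofs come from. Following Harris \cite{Harris}, Pulte \cite{Pulte}, and Hain and Matsumoto \cite{HM}, the Abel-Jacobi invariant of a curve is computed by iterated integrals of length $2$. These have a denominator $2$, which is familiar from Morita's extension of the Johnson homomorphism \cite{Morita}. Galois obstructions to being a direct summand in a product of Jacobians over the ground field are studied by Scavia and Suzuki \cite{SS}, and Ceresa classes of degenerate curves in \cite{CEL}. From Bloch and Esnault \cite{BE} we borrow the idea of moving around, by a large Galois group, a constraint which comes from one place. Our point is that, when $\nu(Z)=0$, the constraints coming from the places of $\Kb$ above $v$ all apply to one trilinear form with values in $\Q_2/\Z_2$, and that they survive any finite extension of $K$. They turn out to be incompatible with the denominator $2$ if the class of $Z$ is odd. The trilinear form is constructed in Section \ref{secform}, and the theorems are proved in Section \ref{secproofs}.

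\section{Curve classes and fundamental groups}\label{secform}
In this section, $A$ has dimension $g\geq3$ and is of type (S) or (U). In case (U), we also assume that there is a place $v$ as in Theorem \ref{theoisog}. Note that an arithmetically general abelian variety is of type (S).

Cohomology groups of varieties are those of their geometric fibers, and Galois cohomology is continuous. We choose a generator of $\Z_2(1)$, so that Tate twists only serve to indicate Galois actions. We identify $H^1(A,\Z_2)$ with $T(-1)$ by $a\mapsto\langle\,\cdot\,,a\rangle$. The space of ${\bf G}$-invariants in $\bigwedge^2V$ has dimension $1$. Hence $A_{\Kb}$ is simple, and the class of any curve in it is an integral multiple of $\gm$.

In case (S), let $S\subset\bigwedge^3V$ be the kernel of the contraction $\bigwedge^3V\rightarrow V(1)$ by the Weil pairing. In case (U), let $S$ be the intersection of this kernel with $V_1\otimes\bigwedge^2V_2$. In both cases $S$ is an absolutely irreducible representation of ${\bf G}$, hence of any open subgroup of $G_K$. From now on we put
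$$P:=S(-2)^*.$$
This is a quotient of $\bigwedge^3V(-1)$, equal in case (S) to the one considered in the introduction. We view $\nu(Z)$ as an element of $\varinjlim_LH^1(L,P)$. The transition maps are injective, as corestriction shows.

Let $w\nmid2$ be a place of $\Kb$ with decomposition group $D_w\subset G_K$. We recall the following facts from \cite[Exp. IX]{SGA7}. The toric part of the semistable reduction of $A$ at $w$ defines an isotropic subspace $N_w\subset V$. An open subgroup of $D_w$ acts on $N_w$ by the cyclotomic character. The space $N_w^\perp$ consists of the vectors fixed by an open subgroup of inertia, and $N_w^\perp/N_w$ is the rational Tate module of the abelian part of the reduction. The Frobenius weights of $N_w$, $N_w^\perp/N_w$ and $V/N_w^\perp$ are $-2$, $-1$ and $0$. We denote by
$$\Omega_w\subset\textstyle\bigwedge^2N_w^\perp$$
the sum of the generalized eigenspaces of Frobenius for the eigenvalues which are not a root of unity times its eigenvalue on $\Q_2(1)$. The Weil pairing vanishes on $\Omega_w$, and for reasons of weights
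\begin{equation}\label{eqomega} N_w\wedge N_w^\perp\subset\Omega_w.\end{equation}
For $\gamma\in G_K$, we have $N_{\gamma w}=\gamma N_w$ and $\Omega_{\gamma w}=\gamma\Omega_w$.

\begin{lemm}\label{lealg} The Abel-Jacobi invariant in $\varinjlim_LH^1(L,P)$ of a $1$-cycle algebraically equivalent to $0$ vanishes.
\end{lemm}
\begin{proof} Such a cycle is the image of a $0$-cycle of degree $0$ on a smooth projective curve $B$ under a correspondence, all defined over some $L$. By functoriality of the Abel-Jacobi map, it suffices to show that any morphism of $G_L$-modules $S(-2)\rightarrow H^1(B,\Q_2)$ is $0$. By irreducibility, a nonzero one would be injective.

In case (S), this is impossible because $S$ has four distinct Hodge-Tate weights at a place above $2$, while $H^1(B,\Q_2)$ has at most two. In case (U), let $w$ be above $v$. The subspaces $N_w\cap V_1$ and $N_w\cap V_2$ have the same dimension $s$, with $1\leq s\leq g/2$. We choose nonzero vectors $x\in N_w\cap V_1$ and $a\in N_w\cap V_2$, and $b\in N_w^\perp\cap V_2$ independent of $a$, which is possible as $g-s\geq2$. Then $x\wedge a\wedge b$ belongs to $S$, which shows that $S(-2)$ has a negative Frobenius weight at $w$. This is not the case for $H^1(B,\Q_2)$.
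\end{proof}

Let $R\subset T\otimes T$ be the kernel of the Weil pairing. For $\omega\in T\otimes T$, we denote by $\overline{\omega}$ its image in $\bigwedge^2V$. The three theorems will be deduced from the following

\begin{prop}\label{propkey} Let $Z$ be a $1$-cycle on $A_{\Kb}$ of class $m\gm$, and let $G\subset G_K$ be a closed subgroup. Assume that $\nu(Z)$ restricts to $0$ on an open subgroup of $G$. Then there exists a $\Z_2$-bilinear map
$$I:T\times R\rightarrow\Q_2/\Z_2$$
with the following properties.

(i) $I(x,a\otimes a)=\frac m2\langle x,a\rangle$ for all $x,a\in T$.

(ii) Let $w\nmid2$ be a place of $\Kb$ such that $G$ contains an open subgroup of $D_w$. Let $x\in N_w\cap T$ and $\omega\in(N_w^\perp\cap T)^{\otimes2}$ satisfy $\overline{\omega}\in\Omega_w$ and $x\wedge\overline{\omega}\in S$. Then $I(x,\omega)=0$.
\end{prop}

\begin{rema}\label{remaauto}{\rm In case (S), the condition $x\wedge\overline{\omega}\in S$ follows from the others. Indeed, $x$ is orthogonal to $N_w^\perp$ and the Weil pairing vanishes on $\Omega_w$.}
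\end{rema}

\subsection{Iterated integrals of length $2$}\label{seciter}
Let $Y$ be a connected projective curve over an algebraically closed field of characteristic $\neq2$, with \'etale fundamental group $\pi$. To $\omega=\sum\alpha_i\otimes\beta_i\in H^1(Y,\Z_2)^{\otimes2}$, we associate the $2$-cocycle $\omega(u,u')=\sum\alpha_i(u)\beta_i(u')$ on $\pi$. We call {\it primitive} of $\omega$ a continuous function $\phi:\pi\rightarrow\Z_2$ such that
\begin{equation}\label{eqprim}\phi(uu')-\phi(u)-\phi(u')=\omega(u,u').\end{equation}
The natural map $H^2(\pi,\Z_2)\rightarrow H^2(Y,\Z_2)$ is injective. Hence a primitive exists if and only if $\sum\alpha_i\cup\beta_i=0$ in $H^2(Y,\Z_2)$, and it is then unique modulo $H^1(Y,\Z_2)$. The same holds with $\Q_2$-coefficients. If $\phi$ is a primitive of $\omega$, the $\Q_2$-valued function
\begin{equation}\label{eqphimoins}\phi^-(u):=\phi(u)-\tfrac12\,\omega(u,u)\end{equation}
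is a primitive of the skew-symmetric part of $\omega$. We identify skew-symmetric tensors with elements of $\bigwedge^2H^1(Y,\Q_2)$ by the projection, so that this skew-symmetric part is the image $\overline{\omega}$ of $\omega$.

Let now $C$ be a smooth projective geometrically connected curve of genus $\geq3$ over a number field $L$, with a base point $c\in C(L)$. Let $R_C^-$ be the kernel of the cup-product on $\bigwedge^2H^1(C,\Q_2)$. The primitives of the elements of $R_C^-$ form an extension of $G_L$-modules
\begin{equation}\label{eqext}0\rightarrow H^1(C,\Q_2)\rightarrow E_C\rightarrow R_C^-\rightarrow0.\end{equation}
The space $E_C$ is the dual of the Lie algebra of the maximal two-step nilpotent pro-$2$ quotient of $\pi_1(C_{\overline{L}},c)$. We will use the following $\ell$-adic version of the theorem of Harris and Pulte.

\begin{theo}\label{theoHM} {\rm (Hain-Matsumoto \cite{HM}.)} Embed $C$ in its Jacobian by means of $c$, and let $\mu\in H^1(L,\bigwedge^3H_1(C,\Q_2)(-1))$ be the Abel-Jacobi invariant of $C-C^-$. Up to a nonzero rational factor independent of $C$, the class of (\ref{eqext}) in $H^1(L,(H_1(C,\Q_2)\otimes R_C^-)^*)$ is the image of $\mu$ under the transpose of the map
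$$H_1(C,\Q_2)\otimes R_C^-\rightarrow\textstyle\bigwedge^3H^1(C,\Q_2)(1)$$
given by Poincar\'e duality and the wedge product.
\end{theo}

Let $f:C\rightarrow A$ be a nonconstant morphism over $L$, with $f(c)=0$ and $f_*[C]=m_f\gm$. It induces $f_*:H_1(C,\Z_2)\rightarrow T$. The adjoint $f^!:T\rightarrow H_1(C,\Z_2)$ of $f_*$ for the two principal polarizations corresponds to $f^*$ by Poincar\'e duality, and satisfies $f_*f^!=m_f$. Let $R^-\subset\bigwedge^2V$ be the kernel of the Weil pairing. As the class of $C$ is proportional to $\gm$, $f^*$ injects $R^-(-2)$ into $R_C^-$. Let $E_f\subset E_C$ be the inverse image of $f^*R^-$.

We consider the set $\Sigma_f$ of bilinear forms $\sigma:V\times E_f\rightarrow\Q_2$ such that
\begin{equation}\label{eqsigma}\sigma(x,\alpha)=\alpha(f^!x)\quad{\rm for}\ x\in V,\ \alpha\in H^1(C,\Q_2).\end{equation}
It is an affine space under $(V\otimes R^-(-2))^*$, with a compatible action of $G_L$. Its class in Galois cohomology is, up to sign, the pull-back of the class of (\ref{eqext}) by $f^!\otimes f^*$.

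Any $\sigma\in\Sigma_f$ defines a bilinear map
$$I_\sigma:T\times R\rightarrow\Q_2/\Z_2,\qquad I_\sigma(x,\omega)=\sigma(x,\phi^-)\ \ {\rm mod}\ \Z_2,$$
where $\phi$ is a $\Z_2$-valued primitive of $f^*\omega$. Such a primitive exists because $\omega\in R$. By (\ref{eqsigma}), the result does not depend on its choice.

\begin{lemm}\label{ledemi} We have $I_\sigma(x,a\otimes a)=\frac{m_f}{2}\langle x,a\rangle$.
\end{lemm}
\begin{proof} Let $\alpha=f^*a$. The function $\phi=\alpha(\alpha-1)/2$ takes values in $\Z_2$ and is a primitive of $\alpha\otimes\alpha$. By (\ref{eqphimoins}), $\phi^-=-\alpha/2$. Thus $\sigma(x,\phi^-)=-\frac12\langle f_*f^!x,a\rangle=-\frac{m_f}2\langle x,a\rangle$.
\end{proof}

\subsection{Specialization}
\begin{proof}[Proof of Proposition \ref{propkey}] By Lemma \ref{lealg}, we can translate the components of $Z$ and assume that
$$Z=\sum_jn_jf_{j*}C_j,\qquad n_j\neq0,$$
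where the $f_j:(C_j,c_j)\rightarrow(A,0)$ are as in Section \ref{seciter}. We choose a number field $L$ over which they are defined, and over which $A$ and the $C_j$ have semistable reduction everywhere. Replacing $G$ by an open subgroup does not change the set of places considered in (ii). We may thus assume that $G\subset G_L$ and that $\nu(Z)$ vanishes on $G$.

Let $M\subset V\otimes R^-$ be the inverse image of $S$ under the wedge product. We choose $\sigma_j\in\Sigma_{f_j}$, and consider the cocycle
\begin{equation}\label{eqcocycle} G_L\rightarrow M(-2)^*,\qquad \gamma\mapsto\sum_jn_j(\gamma\sigma_j-\sigma_j)_{\mid M}.\end{equation}
By Theorem \ref{theoHM} and functoriality of the Abel-Jacobi map for the morphisms $J(C_j)\rightarrow A$, its class is a multiple of the image of $\nu(Z)$ under $P\rightarrow M(-2)^*$. It is therefore a coboundary on $G$. As any linear form on $M$ extends to $V\otimes R^-$, we can modify one of the $\sigma_j$ in such a way that (\ref{eqcocycle}) vanishes identically on $G$. We then set
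$$I:=\sum_jn_jI_{\sigma_j}.$$
Property (i) follows from Lemma \ref{ledemi}.

We now prove (ii). Let $Y_j$ be the geometric special fiber at $w$ of a semistable model of $C_j$, pointed by the specialization of $c_j$. Let $D\subset G$ be an open subgroup of $D_w$ which fixes all the components of the $Y_j$ and acts on $N_w$ by the cyclotomic character. We have $D$-equivariant specialization maps
$$\pi_1(C_{j,\Kb},c_j)\rightarrow\pi_1(Y_j),$$
which identify $H^1(Y_j,\Z_2)$ with the inertia invariants in $H^1(C_j,\Z_2)$ (see \cite[Exp. IX]{SGA7}). We observe the following.

\smallskip
(a) $f_j^*(N_w^\perp\cap T)\subset H^1(Y_j,\Z_2)$, since inertia acts trivially on $N_w^\perp(-1)$.

(b) $H^1(Y_j,\Q_2)$ vanishes on $f_j^!N_w$, since the first space has weights $0$ and $1$, and the second one has weight $-2$.

(c) The cup-product with values in $H^2(Y_j,\Q_2)$ vanishes on $f_j^*\Omega_w$. Indeed, $H^2(Y_j,\Z_2)$ is a sum of copies of $\Z_2(-1)$, and $\Omega_w(-2)$ has no quotient isomorphic to $\Q_2(-1)$.
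\smallskip

By (a) and (c), for any $\eta\in\Omega_w$, the tensor $f_j^*\eta$ has a primitive $\psi_j\in E_{f_j}$ which is pulled back from a primitive on $\pi_1(Y_j)$. It is unique modulo $H^1(Y_j,\Q_2)$. By (b) and (\ref{eqsigma}), the formula
$$\beta(x\otimes\eta)=\sum_jn_j\sigma_j(x,\psi_j)$$
thus defines a linear form $\beta$ on $N_w\otimes\Omega_w(-2)$. The construction of the $\psi_j$ commutes with $D$. Hence, for $\gamma\in D$, the linear form $\gamma\beta-\beta$ is the restriction of $\sum n_j(\gamma\sigma_j-\sigma_j)$. As (\ref{eqcocycle}) vanishes on $D$, the restriction of $\beta$ to the $D$-stable subspace $M\cap(N_w\otimes\Omega_w)$ is $D$-invariant. By definition of $\Omega_w$, no eigenvalue of Frobenius on $N_w\otimes\Omega_w(-2)$ is a root of unity. It follows that
\begin{equation}\label{eqbeta}\beta=0\quad{\rm on}\ M\cap(N_w\otimes\Omega_w).\end{equation}

Let finally $x$ and $\omega$ be as in (ii). By (a), $f_j^*\omega\in H^1(Y_j,\Z_2)^{\otimes2}$. Its cup-product vanishes by (c), because $H^2(Y_j,\Z_2)$ has no torsion. So $f_j^*\omega$ has a $\Z_2$-valued primitive $\phi_j$ on $\pi_1(Y_j)$, which we can use to compute $I_{\sigma_j}(x,\omega)$. The function $\phi_j^-$ is a primitive of $f_j^*\overline{\omega}$ on $\pi_1(Y_j)$, so we can take $\psi_j=\phi_j^-$. We conclude that $I(x,\omega)=\beta(x\otimes\overline{\omega})$ modulo $\Z_2$, and this is $0$ by (\ref{eqbeta}).
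\end{proof}

\section{Cycles of odd class}\label{secproofs}
For orthogonal vectors $a,b\in T$, we write $I(x,a,b)$ for $I(x,a\otimes b)$. Given a symplectic basis $e_1,\ldots,e_g,f_1,\ldots,f_g$ of $T$, with $\langle e_i,f_j\rangle=\delta_{ij}$, we consider the seven triples
\begin{equation}\label{eqseven}(e_i,f_j,f_k),\qquad(e_i+e_j,\,f_i-f_j,\,f_k),\qquad(e_1+e_2+e_3,\,f_1-f_2,\,f_1-f_3),\end{equation}
where $(i,j,k)$ runs through the cyclic permutations of $(1,2,3)$. Each of them spans an isotropic subspace of dimension $3$.

\begin{lemm}\label{leseven} Let $I:T\times R\rightarrow\Q_2/\Z_2$ be a bilinear map which satisfies property (i) of Proposition \ref{propkey}. If $I$ vanishes on the triples (\ref{eqseven}), then $m$ is even.
\end{lemm}
\begin{proof} As $I(x,a,a)$ is additive in $a$, we have $I(x,a,b)=-I(x,b,a)$ for orthogonal $a,b$. The first three triples thus give $I(e_i,f_j,f_k)=0$ whenever $\{i,j,k\}=\{1,2,3\}$. The next three then give
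$$I(e_i,f_i,f_k)=I(e_j,f_j,f_k)=:t_k.$$
Let $e=e_1+e_2+e_3$. For $i\neq k$, we get
$$I(e,f_i,f_k)=I(e_i,f_i,f_k)-I(e_k,f_k,f_i)=t_k-t_i.$$
Since $I(e,f_1,f_1)=m/2$, the last triple gives
$$0=\frac m2-(t_3-t_1)-(t_1-t_2)+(t_3-t_2)=\frac m2\quad{\rm in}\ \Q_2/\Z_2.$$
\end{proof}

\subsection{Arithmetically general abelian varieties}
\begin{proof}[Proof of Theorem \ref{theomain}] By Lemma \ref{lealg}, the second statement follows from the first. Let $Z$ be a $1$-cycle of class $m\gm$ with $\nu(Z)=0$. We have to show that $m$ is even. Proposition \ref{propkey}, applied with $G=G_K$, provides a form $I$ satisfying (ii) at all the places $w$ of $\Kb$ above $v$. By Lemma \ref{leseven}, it suffices to prove that $I(x,a,b)=0$ when $x,a,b\in T$ span an isotropic subspace of dimension $3$.

\medskip
{\bf Case (i).} {\it The toric rank $r$ is at least $2$.} We choose a Lagrangian subspace containing $x,a,b$, and inside it a subspace $N$ of dimension $r$ containing $x$ and $a$. The group $\Sp(T)$ acts transitively on the isotropic subspaces of dimension $r$ of $V$, so $N=N_w$ for some $w$. By (\ref{eqomega}) and Remark \ref{remaauto}, $I(x,a,b)=0$.

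\medskip
{\bf Case (ii).} {\it The toric rank is $1$.} Let $\Gamma\subset\Sp(T)$ be the subgroup of the image of $G_K$ which appears in Definition \ref{defigen}(2). We say that $y\in T$ is a {\it vanishing vector} if it is not divisible by $2$ and, in case (b), satisfies $q(y)=1$. The group $\Gamma$ contains the congruence subgroup of level $2$, so by Witt's theorem it acts transitively on the vanishing vectors. Hence each of them generates $N_w$ for some $w$. We use the following

\begin{lemm}\label{lerankone} If $y$ is a vanishing vector, then $I(y,a,b)=0$ for all orthogonal vectors $a,b\in y^\perp\subset T$.
\end{lemm}

Assuming the lemma, it remains to see that the direct summand $\{a,b\}^\perp$ of $T$, which contains $x$, is generated by vanishing vectors. This is clear in case (a). In case (b), let $W\subset T/2T$ be its reduction modulo $2$. As $W$ has codimension $2$ and $g\geq4$, the symplectic form has rank at least $4$ on $W$. Suppose that all the vectors of $W$ with $q=1$ lie in a hyperplane $W'\subset W$. Then $q$ vanishes on the affine hyperplane $W\setminus W'$. This implies that $W'$ is isotropic, so that the rank is at most $2$, a contradiction. We conclude by Nakayama's lemma.
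\end{proof}

\begin{proof}[Proof of Lemma \ref{lerankone}] Let $B=y^\perp/\Z_2y$, which is a unimodular symplectic lattice of rank $2g-2\geq4$, and let $R_B\subset\bigwedge^2B$ be the kernel of the pairing. By property (i), $I(y,\cdot)$ vanishes on the tensors $a\otimes a$ with $a\in y^\perp$. By property (ii) and (\ref{eqomega}), it vanishes on $y\otimes y^\perp$. It thus induces a linear form
$$I_y:R_B\rightarrow\Q_2/\Z_2,$$
and we have to show that $I_y=0$. For a place $w$ with $N_w=\Q_2y$, let $\Lambda_w\subset R_B$ be the intersection of $R_B$ with the image of $\Omega_w$. This is a saturated sublattice. By (\ref{eqomega}), any lift to $y^\perp\otimes y^\perp$ of an element of $\Lambda_w$ satisfies the assumptions of (ii), so $I_y$ vanishes on $\Lambda_w$. By Nakayama's lemma, it suffices to show that the reductions of the $\Lambda_w$ generate $R_B/2R_B$. Let $\Lambda$ be the subspace they generate.

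We first check that $\dim\Lambda\geq2$. We normalize the eigenvalues of Frobenius on $B\otimes\Q_2$ to have absolute value $1$, so that they come in $g-1\geq2$ pairs $u_i,u_i^{-1}$. As the abelian part is not supersingular, we can assume that $u_1$ is not a root of unity. After replacing $u_2$ by $u_2^{-1}$ if needed, $u_1u_2$ is not a root of unity, and neither is $u_1^{-1}u_2^{-1}$. So $\Lambda_w$ has rank at least $2$.

Next, $\Lambda$ is stable under the stabilizer of $y$ in $\Gamma$. For $u\in y^\perp$, this stabilizer contains the transvection along $u$ or the one along $u+y$, because $q(u+y)=q(u)+1$ in case (b). It thus induces all the transvections of $B/2B$, and $\Lambda$ is stable under $\Sp(B/2B)$.

Finally, we view $\eta\in\bigwedge^2(B/2B)$ as an endomorphism of $B/2B$ by means of the pairing. The transvection $\tau_u$ along $u$ satisfies
$$\tau_u\eta-\eta=u\wedge\eta(u),\qquad\langle u,\eta(u)\rangle=0.$$
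As $\dim\Lambda\geq2$, some $\eta\in\Lambda$ is not a scalar endomorphism, so that $u\wedge\eta(u)\neq0$ for some $u$. Hence $\Lambda$ contains the bivector of one isotropic plane, and therefore of all of them. These bivectors generate $R_B/2R_B$, as one sees in a symplectic basis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corofourier}] Let $Z$ be an integral cycle which is algebraically equivalent to $\Theta^{g-1}/(g-1)!$ with rational coefficients. Then $Z$ has class $\gm$ and $Z-Z^-$ is torsion in ${\rm Griff}_1(A)$, contradicting Theorem \ref{theomain}. By \cite{BeauvilleFourier}, the Fourier transform of $\Theta$ is $\pm\Theta^{g-1}/(g-1)!$, so an integral Fourier transform would provide such a cycle.
\end{proof}

\subsection{Isogeny classes}
\begin{proof}[Proof of Theorem \ref{theoisog}] Let $\mathcal{N}\subset\varinjlim_LH^1(L,P)$ be the $\Q_2$-vector space generated by all the classes $\nu(Z)$. If (ii) fails, $\mathcal{N}$ is finite dimensional by Lemma \ref{lealg}. We assume that $\dim\mathcal{N}<\infty$ and prove (i). Let $w$ be a place of $\Kb$ above $v$. The following lemma will be proved below.

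\begin{lemm}\label{lesubgroup} There exists a closed subgroup $G\subset G_K$ which contains an open subgroup of $D_w$, whose image in ${\rm GL}(V)$ contains an open subgroup $U$ of ${\bf G}$, and such that every class in $\mathcal{N}$ vanishes on an open subgroup of $G$.
\end{lemm}

We choose a symplectic basis $e_i,f_i$ of $V$, with $e_i\in V_1$ and $f_i\in V_2$ in case (U). It generates a self-dual lattice $T_0$. Let $(x_l,a_l,b_l)$, $1\leq l\leq7$, be the corresponding triples (\ref{eqseven}). We have $x_l\wedge a_l\wedge b_l\in S$.

Let $\mathcal{F}$ be the ${\bf G}$-orbit of $N_w$. It is the set of $\Q_2$-points of a flag variety of ${\bf G}$. In case (S), it consists of all the isotropic subspaces of dimension $r$. In case (U), it consists of the isotropic subspaces $N'\oplus N''$, where $N'\subset V_1$ and $N''\subset V_2$ have dimension $s=r/2$. For each $l$, there exists $N_l\in\mathcal{F}$ such that
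\begin{equation}\label{eqNl} x_l,a_l\in N_l,\qquad b_l\in N_l^\perp.\end{equation}
In case (S), this was seen in the previous section. In case (U), we have $s\leq g-2$. We choose $N'$ containing $x_l$ inside $V_1\cap\{a_l,b_l\}^\perp$, and then $N''$ containing $a_l$ inside $V_2\cap N'^\perp$.

The set $UN_w$ is a neighborhood of $N_w$ in $\mathcal{F}$. There exists $h\in{\bf G}$ such that the seven points $hN_l$ belong to it. Indeed, consider the open cell of $\mathcal{F}$ defined by a parabolic subgroup opposite to the stabilizer of $N_w$. By Zariski density, some element of ${\bf G}$ moves the seven points into this cell, and a one-parameter subgroup of ${\bf G}$ contracts the cell to $N_w$. We thus have
$$hN_l=N_{w_l},\qquad w_l=\gamma_lw,\quad\gamma_l\in G.$$
The group $G$ contains an open subgroup of each $D_{w_l}=\gamma_lD_w\gamma_l^{-1}$.

The lattice $T'=hT_0$ is self-dual. It is therefore the Tate module of a principally polarized abelian variety $A'$ isogenous to $A$, defined over a finite extension $K'$ of $K$. Let $Z'$ be a $1$-cycle on $A'$, of class $m$ times the minimal class. Pushing it forward by an isogeny $A'\rightarrow A$, we see that $\nu(Z')\in\mathcal{N}$. So Proposition \ref{propkey} applies to $A'$, $Z'$ and $G\cap G_{K'}$. By (\ref{eqomega}) and (\ref{eqNl}), the resulting form $I$ vanishes on the triples $(hx_l,ha_l,hb_l)$. These are the triples (\ref{eqseven}) of a symplectic basis of $T'$. By Lemma \ref{leseven}, $m$ is even.
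\end{proof}

\begin{proof}[Proof of Lemma \ref{lesubgroup}] We choose a number field $L$ over which $A$ is semistable and a basis $\nu_1,\ldots,\nu_n$ of $\mathcal{N}$ is defined. Let $D=D_w\cap G_L$. The representations $P$ and $P^*(1)$ are direct summands of $\bigwedge^3V(-1)$. As $V$ satisfies the weight-monodromy theorem with weight $-1$, so do they, and their inertia invariants have weights $\leq-1$. Thus $H^0(D,P)=0$, and $H^2(D,P)=0$ by local duality. Since $w\nmid2$, the local Euler characteristic formula gives $H^1(D,P)=0$. We can therefore represent $(\nu_1,\ldots,\nu_n)$ by a continuous cocycle $z:G_L\rightarrow P^n$ which vanishes on $D$. We set
$$G=\{\gamma\in G_L,\ z(\gamma)=0\}.$$
This is a closed subgroup containing $D$, on which the $\nu_i$ vanish.

It remains to see that $\rho(G)$ is open in $\rho(G_L)$, where $\rho$ is the representation on $V$. By \cite{Bogomolov}, $\rho(G_L)$ contains a homothety $\lambda\neq1$. It is central and acts on $P$ by $\lambda$, so $H^1(\rho(G_L),P)=0$. The restriction of $z$ to ${\rm Ker}\,\rho$ is an equivariant homomorphism, whose image is a compact $G_L$-stable $\Z_2$-submodule $\Xi\subset P^n$. Suppose that $\Xi$ does not span $P^n$. As $P$ is absolutely irreducible, a nontrivial linear combination of the $\nu_i$ then vanishes on ${\rm Ker}\,\rho$. It comes from $H^1(\rho(G_L),P)=0$, which contradicts the independence of the $\nu_i$. So $\Xi$ is open, and $z^{-1}(\Xi)={\rm Ker}\,\rho\cdot G$ is an open subgroup of $G_L$.
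\end{proof}

\subsection{Cubic threefolds over $\Q$}
Let $X$ be a smooth cubic threefold over $\Q$. By \cite{CG}, its intermediate Jacobian $J$ is the Albanese variety of the surface of lines of $X$. It is thus defined over $\Q$, and the universal line identifies its Tate module $T$ with $H^3(X,\Z_2(2))$, compatibly with the pairings up to sign.

Let $F$ be a cubic form with integral coefficients defining $X$, and let $p>64$ be a prime. We say that $p$ is a {\it nodal prime} for $F$ if the following conditions hold.

\smallskip
(1) The reduction $X_0$ of $X$ is singular at an $\F_p$-point $o$. In coordinates where $o=(1:0:\ldots:0)$, its equation is $x_0F_2+F_3$, where the quadric $Q=\{F_2=0\}$ and the curve $C=\{F_2=F_3=0\}$ in $\mathbb{P}^3$ are smooth.

(2) The value of $F$ at a lift of $o$ is not divisible by $p^2$.

(3) $\#C(\F_p)\neq p+1$.
\smallskip

\noindent These conditions depend only on $F$ modulo $p^2$. Condition (1) implies that $o$ is an ordinary double point, and is the only singular point of $X_0$.

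\begin{lemm}\label{lenodal} If $p$ is a nodal prime, $J$ has semistable reduction of toric rank $1$ at $p$, and the abelian part is not supersingular. Furthermore, some element of inertia acts on $T/2T$ as the transvection along the generator of the toric part.
\end{lemm}
\begin{proof} The blow-up $\widetilde{X}_0$ of $X_0$ at $o$ is the blow-up of $\mathbb{P}^3$ along $C$, and the exceptional divisor over $o$ is $Q$. With coefficients in $\F_2$ or $\Q_2$, we have an exact sequence
$$H^2(\widetilde{X}_0)\rightarrow H^2(Q)\rightarrow H^3(X_0)\rightarrow H^1(C)(-1)\rightarrow0.$$
The image of the first map is generated by the hyperplane class, and $C$ has genus $4$. Hence $H^3(X_0)$ has dimension $9$.

By Picard-Lefschetz theory \cite[Exp. XV]{SGA7}, $H^3(X_0)$ is the orthogonal of the vanishing cycle $\delta$ in the $10$-dimensional space $H^3(X)$. It follows that $\delta$ is nonzero modulo $2$. By (2), the total space is regular at $o$, so inertia acts through the group of all the transvections $x\mapsto x+t\langle x,\delta\rangle\delta$, $t\in\Z_2$. Thus $J$ has semistable reduction, with toric part generated by $\delta$.

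The eigenvalues of Frobenius on the abelian part are read off from $\delta^\perp/\delta$, so they are those of the Jacobian of $C$. Their sum $p+1-\#C(\F_p)$ is nonzero by (3), and has absolute value at most $8\sqrt p<p$. It is thus prime to $p$, and the abelian part is not supersingular.
\end{proof}

\begin{lemm}\label{ledensity} There exists $\epsilon>0$ such that, for all large $p$, the proportion of the forms $F$ modulo $p^2$ for which $p$ is a nodal prime is at least $\epsilon/p$.
\end{lemm}
\begin{proof} We fix $o$ and a smooth quadric $Q$, and choose $F_3$ at random. The quadric has $p^2+O(p)$ rational points, and the values of $F_3$ at any four distinct points are independent. Hence $\#C(\F_p)$ has mean $p+O(1)$, variance $p+O(1)$, and fourth central moment $3p^2+O(p)$. By the Paley-Zygmund inequality, the square of its distance to the mean is at least half the variance with probability at least $\frac1{12}+o(1)$. For large $p$, condition (3) holds in this event. The probability that $Q$ or $C$ is singular, or that (2) fails, is $O(1/p)$.

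A proportion $p^{-5}$ of the forms are singular at a given point $o$ modulo $p$, and there are more than $p^4$ choices for $o$. The sets of forms satisfying (1) for different choices of $o$ are disjoint. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theocubic}] By Beauville \cite{BeauvilleMono}, the monodromy group of the family of smooth complex cubic threefolds is the stabilizer in $\Sp_{10}(\Z)$ of a quadratic form $q$ modulo $2$. Its closure is the stabilizer $\Gamma$ of $q$ in $\Sp(T)$. The image in ${\rm GL}(T)$ of the arithmetic fundamental group of the parameter space contains $\Gamma$ as a normal subgroup. It preserves $q$, which is the only $\Gamma$-invariant quadratic refinement of the pairing. By Hilbert's irreducibility theorem for $2$-adic Lie extensions \cite[10.6]{SerreMW}, the image of $G_\Q$ is this whole group for all $F$ outside a thin set. Thin sets have density $0$ by \cite[Chapter 13]{SerreMW}.

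By Lemma \ref{ledensity} and the Chinese remainder theorem, the forms without a nodal prime have upper density at most $\prod_{p_0\leq p\leq p_1}(1-\epsilon/p)$, for a fixed $p_0$ and any $p_1$. As $\sum1/p$ diverges, they have density $0$.

Let $F$ be outside these two sets, and let $p$ be a nodal prime for $F$. By Lemma \ref{lenodal}, condition (1) of Definition \ref{defigen} holds at $p$. The transvection along the generator $y$ of the toric part preserves $q$, which forces $q(y)=1$. So condition (2)(b) holds as well, and $J$ is arithmetically general.

Assume finally that $X_{\mathbb{C}}$ has a decomposition of the diagonal. By Theorem \ref{theovoisin}(ii), the minimal class is algebraic on $J_{\mathbb{C}}$, hence on $J_{\overline{\Q}}$ by specialization. Theorem \ref{theomain} then provides an element of infinite order in ${\rm Griff}_1(J)$.
\end{proof}

\end{document}
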